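\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\let\pa=\partial
\let\eps=\varepsilon
\def\R{\mathbf R}
\def\cB{\mathcal B}
\def\cL{\mathcal L}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Blow-up criterion and back flow for the Prandtl equation]
{Blow-up criterion and back flow for the 2-D Prandtl equation with general outer flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2-D Prandtl equation with monotonic data, without any sign condition on the pressure gradient. We prove that the solution stays smooth up to the wall as long as the wall shear, divided by the outer velocity, stays away from zero. Hence it is global under a favorable pressure gradient. In contrast, for every non-constant steady periodic outer flow, and for every steady outer flow between two stagnation points, the infimum of this quantity reaches zero within a time depending only on the outer flow.
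\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Prandtl equation for $t>0$, $y>0$ and $x$ in an open interval $I\subseteq\R$:
\begin{equation}\label{eq:P}
\left\{\begin{aligned}
&\pa_tu+u\pa_xu+v\pa_yu-\pa_y^2u+\pa_xp=0,\\
&\pa_xu+\pa_yv=0,\\
&u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to+\infty}u=U(t,x),\\
&u|_{t=0}=u_0.
\end{aligned}\right.
\end{equation}
The unknown is the velocity $(u,v)$ in the boundary layer. The outer flow $U$ is given, and it determines the pressure through $\pa_tU+U\pa_xU+\pa_xp=0$. The pressure gradient is called favorable where $\pa_xp\le0$ and adverse where $\pa_xp>0$.
\smallskip

For data increasing in $y$, local classical solutions were constructed by Oleinik \cite{OS} with the Crocco transformation, and later in \cite{AWXY,MW} by energy methods. Without monotonicity, the linearized problem can be ill-posed in Sobolev spaces \cite{GD}, and solutions can blow up \cite{EE,KVW}. For monotonic data and a favorable pressure gradient, Xin and Zhang \cite{XZ} constructed global weak solutions. Xin, Zhang and Zhao \cite{XZZ} proved their uniqueness and their interior regularity in the Crocco variables.

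Regularity at the wall is more delicate. For $U\equiv1$, Y. Wang and Z. Zhang \cite{WZ} proved that a monotonic Sobolev solution can be continued as long as the curvature $\pa_y^2u$ is bounded near $y=0$. Recently, Jia, Lei and Yuan \cite{JLY} proved smoothness up to the wall and global existence of classical solutions of the inflow problem, again for $U\equiv1$. They expect their conclusions to extend to favorable pressure gradients.

Under an adverse pressure gradient, one expects the wall shear $\pa_yu|_{y=0}$ to vanish and a back flow to set in. For the steady equation this is proved in \cite{DM,SWZ}. For the unsteady equation, Y.-G. Wang and Zhu \cite{WZhu} showed that the first critical point of the velocity profile must lie on the wall, and that such a point does appear for a class of data. Their results assume that the pressure gradient is adverse throughout and that a classical solution exists on the time interval considered. This leaves two questions. Can a monotonic solution become singular before the wall shear vanishes? And must the wall shear vanish when, as on a closed body, favorable and adverse regions coexist? We answer the first for general outer flows and the second for steady ones.
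\smallskip

Let $U\in C^\infty([0,\infty)\times I)$ and $\kappa=\pa_tU/U$. We assume that
\begin{gather}
U>0,\qquad U(t,x)\to0\ \text{ as $x$ tends to a finite endpoint of }I,\label{ass:U1}\\
\pa_t^i(U\pa_x)^j\pa_xU,\ \ \pa_t^i(U\pa_x)^j\kappa\in L^\infty([0,T]\times I)\quad\text{for all } i,j\ge0,\ T<\infty.\label{ass:U2}
\end{gather}
Thus finite endpoints are stagnation points, and no boundary condition is imposed there. One may take $I=\R$ and any $U$ with $\inf U>0$ that is bounded together with its derivatives. Another example is the flow past a cylinder, $U=2\sin x$ on $(0,\pi)$.

Put $\sigma(s)=s\log(8/s)$. We assume that $\theta=u_0/U(0,\cdot)$ is measurable, is Lipschitz in $y$, and satisfies
\begin{equation}\label{ass:data}
\theta|_{y=0}=0,\qquad 0\le\theta<1,\qquad \lambda(\theta)\le\pa_y\theta\le M\sigma(1-\theta)
\end{equation}
for some constant $M$ and some positive continuous function $\lambda$ on $[0,1)$. This allows Gaussian, exponential, algebraic or slower convergence to the outer flow. No regularity in $x$ and no further compatibility condition is required.

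A \emph{monotonic solution} on $[0,T^*)$ is a solution $u\in C^\infty((0,T^*)\times I\times[0,\infty))$ of \eqref{eq:P} such that $u(t)\to u_0$ in $L^1_{loc}$ as $t\to0$, and such that for each $T<T^*$ the function $\theta=u/U$ satisfies \eqref{ass:data} on $(0,T]$, with $\lambda$ and $M$ depending on $T$. Our first result is a blow-up criterion that involves only the wall shear.

\begin{theorem}\label{thm:1}
Assume \eqref{ass:U1}--\eqref{ass:data}. Then \eqref{eq:P} has a unique monotonic solution with a maximal existence time $T^*\in(0,\infty]$. All the derivatives $\pa_t^i(U\pa_x)^j\pa_y^k(u/U)$ are bounded on $[t_1,T]\times I\times[0,y_1]$ whenever $0<t_1<T<T^*$ and $y_1<\infty$. If $T^*<\infty$, then
\begin{equation}\label{eq:crit}
\tau(t):=\inf_{0<s\le t,\ x\in I}\frac{\pa_yu(s,x,0)}{U(s,x)}\le C(T^*-t)^{\frac12}\qquad\text{for }0<t<T^*.
\end{equation}
If $\pa_xp\le0$, then $T^*=\infty$.
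\end{theorem}

The second result is a local form of the criterion. It applies to the above solution at $T=T^*$. Since nothing is assumed upstream, it also applies to problems with inflow data.

\begin{theorem}\label{thm:2}
Let $I'$ be an open interval and let $U\in C^\infty((t_0,T]\times I')$ be positive. Let $u$ be a smooth solution of the first three lines of \eqref{eq:P} in $(t_0,T)\times I'\times[0,\infty)$ such that $\theta=u/U$ satisfies $0<\pa_y\theta\le M\sigma(1-\theta)$. Set
\[
\Sigma=\Big\{x_0\in I':\ \liminf_{(t,x)\to(T,x_0)}\pa_yu(t,x,0)=0\Big\}.
\]
\begin{itemize}
\item[(i)] $u$ extends smoothly to $(t_0,T]\times(I'\setminus\Sigma)\times[0,\infty)$, with $\pa_yu>0$.
\item[(ii)] $\{T\}\times\Sigma$ is contained in the closure of $\{\pa_xp>0\}$.
\item[(iii)] If $\pa_xp(T,x_0)>0$, then $u$ extends continuously to $t=T$ for $x$ near $x_0$ and all $y\ge0$, and $\pa_yu\ge cy$ near $(T,x_0,0)$ for some $c>0$.
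\end{itemize}
\end{theorem}

The third result shows that \eqref{eq:crit} does occur, however weak the adverse pressure gradient is.

\begin{theorem}\label{thm:3}
Let $U=U(x)$ satisfy \eqref{ass:U1}--\eqref{ass:U2}. Assume either that $I=\R$ and $U$ is periodic and non-constant, or that $I$ is bounded. Then there exists $T_U<\infty$, depending only on $U$, such that $T^*\le T_U$ for all data satisfying \eqref{ass:data}.
\end{theorem}

In particular, for a positive steady periodic outer flow, a monotonic solution is global if and only if $U$ is constant. If $U$ is not constant and the datum has the same period, then $\Sigma\neq\emptyset$ at $T=T^*$.

\begin{remark}
For $U\equiv1$, the Crocco transform of the Sobolev solution in \cite{WZ} is an admissible solution in the sense of Section 2. So that solution is the one in Theorem \ref{thm:1}, and the curvature condition of \cite{WZ} always holds. For this particular $U$, smoothness up to the wall is due to \cite{JLY}. What is new here is the treatment of general $U$, including adverse pressure gradients and stagnation points, and the unconditional Theorem \ref{thm:3}. Proposition \ref{prop:reg} below also shows that the global weak solutions of \cite{XZZ}, for a smooth favorable outer flow and an impermeable wall, are smooth up to the wall.
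\end{remark}

\begin{remark}
$T^*$ is the life span in the monotonic class. We do not claim that a derivative of $u$ becomes infinite at $T^*$; the computations in \cite{VS} indicate that the singularity comes later. Nor do we claim that the exponent in \eqref{eq:crit} is optimal.
\end{remark}

The proofs use the conservative form of the Crocco equation and its $L^1$ structure, as in \cite{XZ,XZZ}. The one deep result we import is the interior H\"older estimate for kinetic equations \cite{GIMV,WZL}. In \cite{JLY}, the boundary H\"older estimate rests on the fundamental solution of the Kolmogorov equation in a half space. We observe instead that the equation has both a divergence and a non-divergence form, so that an explicit barrier, in the spirit of Bony's propagation of maxima \cite{Bony}, carries the interior estimate to the wall. The pressure is a lower order term in this argument, and its sign plays no role. Higher regularity then follows by adapting three classical tools: a Fourier argument from velocity averaging (see \cite{Bou}), Campanato's iteration, and the iteration of difference quotients in \cite[Section 5.3]{CC}.

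For Theorem \ref{thm:3}, we regard $1/\pa_yu$ as a density in the phase plane $(x,u)$. For a global solution, we show that its mass would have to grow both linearly and sublinearly in time.

\section{Crocco transformation and comparison principle}

\subsection{Crocco transformation}
Let $\theta=u/U$ and
\begin{equation}\label{eq:coef}
b=\eta U,\qquad A=(1-\eta)\big(\kappa+(1+\eta)\pa_xU\big).
\end{equation}
The first equation of \eqref{eq:P} reads $\pa_t\theta+u\pa_x\theta+v\pa_y\theta-\pa_y^2\theta=A(t,x,\theta)$. We introduce
\[
\eta=\theta,\qquad w(t,x,\eta)=\pa_y\theta,\qquad\rho=1/w,\qquad y=Y(t,x,\eta)=\int_0^\eta\rho\,d\eta'.
\]
We have $\pa_tY=-\rho\pa_t\theta$, $\pa_xY=-\rho\pa_x\theta$ and $\pa_x\int_0^Yu\,dy=u\pa_xY-v$. Hence the equation for $\theta$, multiplied by $-\rho$, becomes $\pa_tY+\pa_x\int_0^\eta b\rho\,d\eta'+A\rho+\pa_\eta w=0$. This is equivalent to
\begin{equation}\label{eq:C}
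\pa_t\rho+\pa_x(b\rho)+\pa_\eta(A\rho+\pa_\eta w)=0,\qquad J[w]:=\Big(\frac Aw+\pa_\eta w\Big)\Big|_{\eta=0}=0.
\end{equation}
The left side of the first equation equals $-w^{-2}\cL w$, where
\[
\cL w=Dw+Bw-w^2\pa_\eta^2w,\qquad D=\pa_t+b\pa_x+A\pa_\eta,\qquad B=-\pa_xb-\pa_\eta A.
\]

We shall also use the variable $z=\eta U=u$ and the unknown $f=Uw=\pa_yu$. With $P=\pa_xp$, we have $D(\eta U)=-P$ and $dz/f=d\eta/w$, and the problem becomes
\begin{equation}\label{eq:K}
\pa_tf+z\pa_xf-P\pa_zf=f^2\pa_z^2f,\qquad f\pa_zf|_{z=0}=P.
\end{equation}
This is \eqref{eq:C} with $(\eta,w,b,A)$ replaced by $(z,f,z,-P)$, and we use the notation $\rho,D,\cL,J$ for it as well.

By $K\ge1$ we denote a bound for $|\kappa|+2|\pa_xU|$ on the time interval under consideration. For the coefficients \eqref{eq:coef}, we have $B=\kappa+\eta\pa_xU$ and
\[
|A|\le K(1-\eta),\qquad|B|\le K.
\]
The weight $\mu(x)=\min\{\operatorname{dist}(x,\pa I),(1+x^2)^{-1}\}$ is integrable on $I$. By \eqref{ass:U1}--\eqref{ass:U2}, $U|\mu'|\le C_0\mu$ on bounded time intervals. So for $\eps>0$, the function $\mu_\eps=(e^{-C_0t}\mu-\eps)_+$ has compact support in $x$ and satisfies $D\mu_\eps\le0$.

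\subsection{Weak solutions and comparison}
Consider a box $\cB=[t_0,t_1]\times I'\times Z$, where $I'$ is an open interval and $Z$ is either $[0,\eta_1)$ or an open interval in $(0,\infty)$. A \emph{weak solution} of \eqref{eq:C} is a positive function $w$ with $w,\rho\in L^\infty_{loc}(\cB)$ and $\pa_\eta w\in L^2_{loc}(\cB)$, such that
\begin{equation}\label{eq:weak}
\Big[\int\rho\varphi\,dxd\eta\Big]_{t_0}^t=\int_{t_0}^t\!\!\int\big(\rho D\varphi+\pa_\eta w\,\pa_\eta\varphi\big)
\end{equation}
for all $t\in[t_0,t_1]$ and all Lipschitz $\varphi$ with compact support in $\cB$. The test functions need not vanish on the wall. This notion is preserved by the change from $(\eta,w)$ to $(z,f)$. A weak solution in $[t_0,t_1]\times I\times[0,1)$ with coefficients \eqref{eq:coef} is called \emph{admissible} if
\begin{equation}\label{eq:adm}
\lambda(\eta)\le w\le M\sigma(1-\eta)
\end{equation}
for some $\lambda$ and $M$ as in \eqref{ass:data}.

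We recall a standard chain rule. Suppose that, locally, $d\in L^2_{t,x}H^1_\eta$ is weakly continuous in $t$ with values in $L^2$, and that $h=\pa_td+\pa_x(bd)\in L^2_{t,x}(H^1_\eta)'$. If $S\in C^2$ and $S''$ is bounded, then
\begin{equation}\label{eq:chain}
\Big[\int S(d)\varphi\Big]_{t_0}^t=\int_{t_0}^t\!\!\int\Big(S(d)(\pa_t+b\pa_x)\varphi+\big(S(d)-dS'(d)\big)\varphi\,\pa_xb\Big)+\int_{t_0}^t\langle h,S'(d)\varphi\rangle.
\end{equation}
Indeed, after mollification in $x$ this is the usual parabolic chain rule, and the commutator with $\pa_x(b\,\cdot)$ tends to zero in $L^2_{loc}$ by Friedrichs' lemma. The choice $S(d)=d^2$ justifies the energy estimates below and shows that $d$ is continuous in $t$ with values in $L^2_{loc}$.

A \emph{subsolution} is either a weak solution, or a continuous function on $\cB$ which is $C^2$ and satisfies $\cL w\le0$ on the set where it is positive. A \emph{supersolution} is either a weak solution, or a positive $C^2$ function with $\cL w\ge0$. For weak solutions we set $J[w]=0$. The following inequality is of Kato type.

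\begin{lemma}\label{lem:kato}
Let $w_1$ be a subsolution and $w_2$ a supersolution. Put $G=(w_1-w_2)_+$ and $g=(1/w_2-1/w_1)\mathbf 1_{\{G>0\}}$. For every test function $\varphi\ge0$,
\[
\Big[\int g\varphi\Big]_{t_0}^t\le\int_{t_0}^t\!\!\int\big(gD\varphi-\pa_\eta G\,\pa_\eta\varphi\big)+\int_{t_0}^t\!\!\int_{\{\eta=0,\,G>0\}}\big(J[w_2]-J[w_1]\big)\varphi.
\]
\end{lemma}

\begin{proof}
The statement is local, and $g=G=0$ near any point where $w_1\le0$. So we may assume $w_1>0$. Let $\rho_i=1/w_i$, $d=\rho_2-\rho_1$ and $a(\rho)=\rho^{-2}$. For $\psi\ge0$,
\[
\langle h,\psi\rangle\le\int\big(Ad-a(\rho_2)\pa_\eta\rho_2+a(\rho_1)\pa_\eta\rho_1\big)\pa_\eta\psi+\int_{\eta=0}\big(J[w_2]-J[w_1]\big)\psi.
\]
Use \eqref{eq:chain} with $S=0$ on $(-\infty,0]$, $S'=1$ on $[\delta,\infty)$ and $0\le S''\le2/\delta$. The integrand containing $S''$ is
\[
\varphi S''(d)\pa_\eta d\,\Big(Ad-a(\rho_2)\pa_\eta d-\big(a(\rho_2)-a(\rho_1)\big)\pa_\eta\rho_1\Big)\le C\varphi\mathbf 1_{\{0<d<\delta\}}|\pa_\eta d|\big(1+|\pa_\eta\rho_1|\big).
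\]
Moreover $|S(d)-dS'(d)|\le\delta$. The lemma follows by dominated convergence as $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:comp}
In Lemma \ref{lem:kato}, assume that $w_1\le w_2$ at $t=t_0$, and that $J[w_2]\le J[w_1]$ a.e.\ on $\{\eta=0,\ w_1>w_2\}$. Then $w_1\le w_2$ in $\cB$ in each of the following cases:
\begin{itemize}
\item[(a)] $w_1\le w_2$ outside a compact subset of $\cB$;
\item[(b)] $\cB=[t_0,t_1]\times I\times[0,1)$, the coefficients are \eqref{eq:coef}, and $(w_1)_+\to0$ uniformly as $\eta\to1$.
\end{itemize}
In particular, an admissible solution is determined by its initial value.
\end{lemma}

\begin{proof}
In case (a), take $\varphi=1$ near the compact set. In case (b), let $t_0=0$ and take $\varphi=\mu_\eps\,(e^{-Kt}(1-\eta)-\delta)_+$. Then $D\varphi\le0$, and
\[
-\int_0^1\pa_\eta G\,\pa_\eta\varphi\,d\eta=e^{-Kt}\mu_\eps\big(G|_{\eta=1-\delta e^{Kt}}-G|_{\eta=0}\big)\le\mu_\eps\,G|_{\eta=1-\delta e^{Kt}}.
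\]
The right side tends to zero uniformly as $\delta\to0$. Hence $\int g(t)\mu_\eps(1-\eta)=0$ for every $\eps>0$.
\end{proof}

We end this section with the interior H\"older estimate \cite[Theorem 3]{GIMV}; see also \cite{WZL}. For $X_0=(t_0,x_0,z_0)$, let
\[
Q_r(X_0)=\big\{t_0-r^2<t\le t_0,\ |x-x_0-(t-t_0)z_0|<r^3,\ |z-z_0|<r\big\},\qquad Q_r=Q_r(0).
\]

\begin{proposition}\label{prop:GIMV}
Let $g\in L^\infty_tL^2_{x,z}\cap L^2_{t,x}H^1_z$ be a weak solution of
\[
\pa_tg+z\pa_xg=\pa_z(a\pa_zg)+P\pa_zg\quad\text{in }Q_r(X_0),
\]
where $a,P$ are measurable, $0<a_1\le a\le a_2$ and $|P|\le a_2$. Then $\|g\|_{C^\alpha(Q_{r/2}(X_0))}\le C\|g\|_{L^2(Q_r(X_0))}$, with $\alpha=\alpha(a_1,a_2)>0$ and $C=C(a_1,a_2,r,z_0)$.
\end{proposition}

\section{Monotonicity and local existence}

\subsection{Upper and lower bounds}
On $(0,2]$ we have $0<s\sigma'\le\sigma$, $\sigma\ge s$ and $\sigma\sigma''\le-1$. On $[1,2]$ we have $\sigma\sigma'\ge\frac12$. Therefore, for $0\le\eps\le1$ and $M(t)\ge\sqrt{2K}$, the function $\overline w=M(t)\sigma(1-\eta+\eps)$ satisfies
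\begin{equation}\label{eq:super}
\cL\overline w\ge\big(M'/M-2K+M^2\big)\overline w,\qquad J[\overline w]\le0.
\end{equation}
It is a supersolution if $M$ is constant, and also if $M(t)^2=2K+1/(t+\delta)$ with $\delta>0$. Taking $\eps=0$ and letting $\delta\to0$, we obtain from Lemma \ref{lem:comp}(b) the following bounds.

\begin{lemma}\label{lem:upper}
An admissible solution on $[0,T]$ satisfies $w\le(2K+1/t)^{1/2}\sigma(1-\eta)$. If $w\le M\sigma(1-\eta)$ at $t=0$ and $M\ge\sqrt{2K}$, then this bound holds on $[0,T]$.
\end{lemma}

The next two lemmas say that monotonicity can only be lost at the wall. They are quantitative versions, with no sign condition on $\pa_xp$, of an observation in \cite{WZhu}.

\begin{lemma}\label{lem:lower}
Let $w$ be a weak solution in $[0,T]\times I\times[0,1)$ and let $m,\delta>0$. If $w\ge m$ on $\{\eta=0\}$ and on $\{t=0,\ \eta\le1-\delta\}$, then
\[
w\ge me^{-Kt}\big(e^{-Kt}(1-\eta)-\delta\big).
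\]
\end{lemma}

\begin{proof}
Call the right side $\underline w$. Where it is positive, $\cL\underline w=(B-K)\underline w-me^{-2Kt}(K(1-\eta)+A)\le0$. Since $\underline w\le w$ on the wall and at $t=0$, Lemma \ref{lem:comp}(b) applies.
\end{proof}

\begin{lemma}\label{lem:local}
In the setting of Theorem \ref{thm:2}, let $f$ be the corresponding solution of \eqref{eq:K}. Let $x_0\in I'$ and $0\le z_0<U(T,x_0)$.
\begin{itemize}
\item[(a)] If $z_0>0$, or $x_0\notin\Sigma$, or $P\le0$ near $(T,x_0)$, then $f\ge c>0$ near $(T,x_0,z_0)$.
\item[(b)] If $P(T,x_0)>0$, then $f\ge c\sqrt z$ near $(T,x_0,0)$ for some $c>0$.
\end{itemize}
\end{lemma}

\begin{proof}
In (b), put $z_0=0$. We work in the set where $T-R\le t<T$, $|x-x_0|<3R$, $|z-z_0|<3R$ and $z\ge0$. Here $R$ is so small that this set lies in the domain of $f$ and avoids the wall if $z_0>0$. If $z_0=0$, we also require on it $\inf f|_{z=0}>0$, $P\le0$ or $\inf P>0$, according to the case. Let $L\ge1$ be a bound for $z+|P|$ on this set, and put
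\[
t_1=T-R/L,\qquad q=\big(R+L(T-t)\big)^2-(x-x_0)^2-(z-z_0)^2.
\]
For $t\ge t_1$, we have $Dq\le0$ on $\{q\ge0\}$.

For (a), let $\underline f=me^{-(t-t_1)}q$. If $m>0$ is small, then $\cL\underline f\le-\underline f+2m\underline f^2\le0$ on $\{q>0\}$, and $\underline f\le f$ at $t=t_1$. When $z_0=0$, either $\underline f\le f$ on the wall for small $m$, or $J[\underline f]=-P/\underline f\ge0$.

For (b), let $\underline f=m\sqrt z\,q$, which vanishes on the wall. Where it is positive, $\cL\underline f\le mqz^{-1/2}(-P/2+Cm^2)$. For small $m$ this is negative, and $\underline f\le f$ at $t=t_1$.

In both cases, Lemma \ref{lem:comp}(a) gives $f\ge\underline f$ for $t_1\le t<T$.
\end{proof}

\subsection{Local existence}
The point of the next proposition is that the existence time depends only on a lower bound for the datum near the wall.

\begin{proposition}\label{prop:exist}
Let $w_0$ be measurable and satisfy \eqref{eq:adm}. Assume that $w_0\ge m$ for $\eta\le\frac12$, where $0<m\le1$. Then there is an admissible solution on $[0,cm^2]$ with initial value $w_0$. The constant $c\in(0,1]$ depends only on the bound $K$ on $[0,1]$.
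\end{proposition}

\begin{proof}
We may assume $M\ge\sqrt{2K}$. Let $T\le1$ be fixed below and let $n$ be large.
\smallskip

\emph{Step 1. Approximate solutions.} Let $a_n(\rho)=\rho^{-2}$ on $[1/n,6n]$, extended continuously to $\R$ by constants. We solve, in $(0,T)\times I\times(0,1)$,
\begin{equation}\label{eq:app}
\pa_t\rho+\pa_x(b\rho)+\pa_\eta\big(A\rho-a_n(\rho)\pa_\eta\rho\big)=0,\qquad\rho|_{\eta=1}=n,\qquad\rho|_{t=0}=\min\{1/w_0,n\},
\end{equation}
with zero flux at $\eta=0$. First replace $a_n(\rho)$ by a given measurable $a$ with $(6n)^{-2}\le a\le n^2$. For $\varphi$ compactly supported in $x$,
\[
\Big|\int\pa_x(b\varphi)\varphi\mu\,dx\Big|=\frac12\Big|\int(\mu\pa_xb-b\mu')\varphi^2dx\Big|\le C\int\varphi^2\mu\,dx.
\]
So the bilinear form of the linear problem for $\rho-n$, with the weight $e^{-C't}\mu$ and $C'$ large, is coercive on smooth test functions. Lions' form of the Lax--Milgram lemma \cite{Lions} gives a solution with $\rho,\pa_\eta\rho$ bounded in $L^2(\mu\,dtdxd\eta)$, uniformly in $a$. It is unique by \eqref{eq:chain} with $S(d)=d^2$ and $\varphi=\mu_\eps$.

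In the variables $(t,x,z)$, the function $\rho/U$ solves the equation of Proposition \ref{prop:GIMV} with diffusion coefficient $U^2a$. Hence these solutions form a precompact family for locally uniform convergence in the interior. Together with uniqueness, this shows that $a\mapsto a_n(\rho)$ is a continuous compact map of the closed convex set $\{(6n)^{-2}\le a\le n^2\}\subset L^2(\mu\,dtdxd\eta)$ into itself. Schauder's theorem gives a solution $\rho_n$ of \eqref{eq:app}.
\smallskip

\emph{Step 2. Barriers.} Fix a smooth $\phi:[0,\infty)\to[0,\frac12]$ with $\phi(s)=(1+s)/8$ on $[0,1]$, $\phi\ge\frac18$ on $[0,2]$, $\phi'\le0$ on $[2,3]$, and $\phi=0$ on $[3,\infty)$. Then $\phi'\le C\phi$. Set
\[
\underline w=e^{-Nt}\Big(\frac1{2n}+m\phi\Big(\frac{\eta+Kt}\delta\Big)\Big),\qquad\delta=\frac{m^2}{64e^2K},\qquad\overline w=M\sigma\Big(1-\eta+\frac1n\Big).
\]
Since $0\le K+A\le2K$, and $\underline w\le m$ for large $n$,
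\[
\cL\underline w\le\big(K-N+CK/\delta+Cm^2/\delta^2\big)\underline w.
\]
Choose $N=1/(cm^2)$, with $c=c(K)$ so small that $\cL\underline w\le0$ and $N\ge K/\delta$. Put $T=1/N$. For $t\le T$ and $\eta=0$ we have $\underline w\,\pa_\eta\underline w\ge m^2/(64e^2\delta)=K$, so $J[\underline w]\ge0$. By \eqref{eq:super}, $\cL\overline w\ge0$ and $J[\overline w]\le0$.

For large $n$, both $1/\underline w$ and $1/\overline w$ take values in $[1/n,6n]$. The inequalities $1/\overline w\le\rho_n\le1/\underline w$ hold at $t=0$ and at $\eta=1$. The proof of Lemma \ref{lem:kato} applies to \eqref{eq:app}, because $a_n$ is positive and Lipschitz. We may take $\varphi=\mu_\eps$ in it, because $S'(d)$ vanishes at $\eta=1$. Thus these inequalities hold everywhere. In particular $w_n=1/\rho_n$ is a weak solution of \eqref{eq:C}.
\smallskip

\emph{Step 3. The limit.} We have $w_n\le\overline w$, and $w_n\ge m/(8e)$ on the wall. By Lemma \ref{lem:lower}, $w_n$ has a positive lower bound independent of $n$ on each set $\{\eta\le\eta_1\}$, $\eta_1<1$. The energy estimate then bounds $\pa_\eta w_n$ in $L^2_{loc}([0,T]\times I\times[0,1))$. By Proposition \ref{prop:GIMV}, a subsequence converges locally uniformly in $(0,T]\times I\times(0,1)$. The limit satisfies \eqref{eq:weak} and \eqref{eq:adm}.
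\end{proof}

\section{Gradient estimates up to the boundary}

In this section, $\cB=[t_0,t_1]\times I'\times Z$ is a bounded box in the variables $(t,x,z)$. An \emph{inner box} is a box $\cB'\subset\cB$ at positive distance from all faces of $\cB$ except $\{t=t_1\}$ and $\{z=0\}$. H\"older norms are taken in the Euclidean sense.

\begin{proposition}\label{prop:reg}
Let $P(t,x)$ be smooth and bounded together with its derivatives. Let $f$ be a weak solution of \eqref{eq:K} in $\cB$ with $\Lambda^{-1}\le f\le\Lambda$. Then $f$ is smooth on every inner box $\cB'$, and $\|f\|_{C^k(\cB')}\le C_k$. The constant depends only on $k$, $\Lambda$, $\sup Z$, the bounds for $P$ and its derivatives, and the distance from $\cB'$ to the faces just specified.
\end{proposition}

We treat the case $0\in Z$. In the other case, Lemma \ref{lem:holder} is replaced by Proposition \ref{prop:GIMV}, and no reflection is needed in Lemma \ref{lem:lin}. Note that $\rho=1/f$ solves
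\begin{equation}\label{eq:rho}
\pa_t\rho+z\pa_x\rho=\pa_z\big(\rho^{-2}\pa_z\rho+P\rho\big),\qquad\big(\rho^{-2}\pa_z\rho+P\rho\big)\big|_{z=0}=0.
\end{equation}

\subsection{H\"older estimate}

\begin{lemma}\label{lem:holder}
There exists $\alpha=\alpha(\Lambda)>0$ such that $\|f\|_{C^\alpha(\cB')}\le C$.
\end{lemma}

\begin{proof}
Take a point of the wall as the origin, and let $Q_r^+=Q_r\cap\{z\ge0\}$. We claim that there are $\vartheta,\gamma\in(0,1)$, depending only on $\Lambda$, such that for small $r$,
\begin{equation}\label{eq:osc}
\osc_{Q^+_{\vartheta r}}f\le(1-\gamma)\osc_{Q_r^+}f+Cr.
\end{equation}
The function $f(r^2t,r^3x,rz)$ solves \eqref{eq:K} with $rP$ in place of $P$. So we may work in $Q_1^+$, with $|P|\le\eps=Cr\le1/(8\Lambda^2)$.

Let $m_-$ and $m_+$ be the infimum and supremum of $f$ in $Q_1^+$, and let $d=m_+-m_-$. Apply Proposition \ref{prop:GIMV} to $\rho-1/m_+$. It gives $\delta=\delta(\Lambda)\in(0,\frac14)$ such that $f(-\frac12,\cdot)$ has oscillation at most $d/4$ on the disc of radius $\delta$ centered at $(x,z)=(-\frac18,\frac12)$. Thus, on this whole disc,
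\begin{equation}\label{eq:alt}
\text{either}\quad f(-\tfrac12,\cdot)\ge m_-+d/4\quad\text{or}\quad f(-\tfrac12,\cdot)\le m_+-d/4.
\end{equation}

We carry this information to the origin along the curve $(x,z)=(-t^2/2,-t)$. For $-\frac12\le t\le0$, let
\[
q=\delta^2-e^{L(t+\frac12)}\big(x+t^2/2\big)^2-(z+t)^2,\qquad\psi=e^{-N(t+\frac12)}q_+^3,\qquad L=8\Lambda^2/\delta^2.
\]
Since $D(x+t^2/2)=z+t$ and $D(z+t)=1-P$, on $\{q>0\}$ we have
\[
Dq\le-L\delta^2+Lq+C_L|z+t|.
\]
For every $a\in[(2\Lambda)^{-2},(2\Lambda)^2]$, it follows that on this set
\begin{align*}
e^{N(t+\frac12)}\big(D\psi-a\pa_z^2\psi\big)&=q\big(-Nq^2+3qDq+6aq-24a(z+t)^2\big)\\
&\le q\big(-(N-3L)q^2+3C_Lq|z+t|-6\Lambda^{-2}(z+t)^2\big)\le0,
\end{align*}
provided $N=N(\Lambda)$ is large. Moreover $\pa_z\psi\ge0$ at $z=0$. Put
\[
\Psi=\frac d4\psi-2\Lambda\eps(2+t-z).
\]
Then $D\Psi-a\pa_z^2\Psi\le0$ for all $a$ as above, and $\pa_z\Psi\ge2\Lambda\eps$ on the wall. Both $m_-+\Psi$ and $m_+-\Psi$ take values in $[(2\Lambda)^{-1},2\Lambda]$. Hence $m_-+\Psi$ is a subsolution with $J\ge0$, and $m_+-\Psi$ is a supersolution with $J\le0$.

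Outside the support of $\psi$, which lies in $\{|x|\le\frac38,\ z\le\frac34\}$, we have $\Psi\le0$. By \eqref{eq:alt} and Lemma \ref{lem:comp}(a), either $f\ge m_-+\Psi$ or $f\le m_+-\Psi$ for $t\ge-\frac12$. Since $\psi(0)>0$, we have $\psi\ge4\gamma$ on $Q_\vartheta^+$ for suitable $\gamma,\vartheta$. This proves \eqref{eq:osc}.

By iteration, $\osc_{Q_r^+}f\le Cr^{\alpha_1}$ for some $\alpha_1>0$. Now take two points at a small distance $h$. Choose the origin on the wall so that the later point is $(0,0,z)$. If $z\le h^{1/6}$, both points lie in $Q^+_r$ with $r=2h^{1/6}$. Otherwise we rescale with $r=2z$. The later point becomes $(0,0,\frac12)$, the distance becomes at most $h^{1/2}$, and Proposition \ref{prop:GIMV} applies. In both cases the values of $f$ differ by at most $Ch^\alpha$.
\end{proof}

\subsection{Linear estimates}
Even reflection across the wall turns $z\pa_x$ into $|z|\pa_x$. This leads to the following model problem.

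\begin{lemma}\label{lem:model}
Let $b(z)=|z+c|-c$ with $c\ge0$, and let $a_0\in[\Lambda^{-2},\Lambda^2]$ be constant. If $k,\pa_zk\in L^2(Q_{1/2})$ and $\pa_tk+b\pa_xk=a_0\pa_z^2k$, then
\[
\big\|(k,\pa_tk,\pa_xk,\pa_zk,\pa_z^2k)\big\|_{L^\infty(Q_{1/4})}\le C(\Lambda)\|k\|_{L^2(Q_{1/2})}.
\]
\end{lemma}

\begin{proof}
For a cut-off function $\chi$,
\begin{equation}\label{eq:cut}
(\pa_t+b\pa_x-a_0\pa_z^2)(\chi k)=G_0+\pa_zG_1,
\end{equation}
where $G_0=k(\pa_t+b\pa_x+a_0\pa_z^2)\chi$ and $G_1=-2a_0k\pa_z\chi$. First take $\chi=1$ on $Q_{1/3}$. Extend $G_0,G_1$ by zero to $t>0$ and solve \eqref{eq:cut} forward in $\{|z|<1\}$ with Dirichlet conditions. This extends $k|_{Q_{1/3}}$ to a solution for $|t|<\frac19$, with controlled $L^2$ norm. So it suffices to prove an interior estimate, and we now let $\chi$ have compact support in time as well.

Let $\widehat k(\omega,\xi,\cdot)\in H_0^1(-1,1)$ be the Fourier transform of $\chi k$ in $(t,x)$. Put $E=\|\widehat G_0\|_{L^2_z}^2+\|\widehat G_1\|_{L^2_z}^2$. Testing the transformed equation with $\widehat k$ and taking real parts gives $\|\widehat k\|_{H^1_z}^2\le CE$. Suppose $N=|(\omega,\xi)|>8$, and let $\delta=N^{-1/3}$. Let $\zeta(z)$ be the truncation of $(\omega+b\xi)/(\delta N)$ to $[-1,1]$, so that $|\zeta'|\le1/\delta$. Testing with $\zeta\widehat k$ and taking imaginary parts gives
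\[
\delta N\int_{\{|\omega+b\xi|\ge\delta N\}}|\widehat k|^2dz\le CE/\delta.
\]
The complementary set is empty if $|\xi|<N/4$. Otherwise its measure is at most $16\delta$, since $b$ consists of at most two pieces of slope $\pm1$. As $\|\widehat k\|^2_{L^\infty_z}\le CE$, we get
\[
\|\widehat k\|_{L^2_z}^2\le CE\big(\delta+\delta^{-2}N^{-1}\big)\le CN^{-1/3}E.
\]
Thus, locally, $k\in L^2_zH^s_{t,x}$ implies $k\in L^2_zH^{s+1/6}_{t,x}$. By iteration and by the equation, $k\in H^2_zH^s_{t,x}$ for every $s$. This bounds $k$ and its first derivatives, and the equation then bounds $\pa_z^2k$.
\end{proof}

\begin{lemma}\label{lem:lin}
Let $a\in C^\alpha(\cB)$ with $\Lambda^{-2}\le a\le\Lambda^2$. Let $g\in L^\infty(\cB)$, with $\pa_zg\in L^2(\cB)$, be a weak solution of
\[
\pa_tg+z\pa_xg=\pa_z(a\pa_zg+F),\qquad(a\pa_zg+F)|_{z=0}=0.
\]
There exists $\beta>0$, depending only on $\alpha,\Lambda,\|a\|_{C^\alpha}$, such that on every inner box,
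\begin{align}
\|g\|_{C^\beta(\cB')}&\le C\big(\|g\|_{L^\infty(\cB)}+\|F\|_{L^\infty(\cB)}\big),\label{eq:lin0}\\
\|\pa_zg\|_{C^\beta(\cB')}&\le C\big(\|g\|_{L^\infty(\cB)}+\|F\|_{C^\alpha(\cB)}\big).\label{eq:lin1}
\end{align}
\end{lemma}

\begin{proof}
In each estimate we normalize the bracket on the right to be $1$. Extend $g,a$ evenly and $F$ oddly in $z$. The equation then holds across $z=0$, with $|z|\pa_x$ in place of $z\pa_x$. Fix $X\in\cB'$, put $a_0=a(X)$, and let $\|\cdot\|_r$ be the $L^2$ norm on $Q_r(X)$ for the normalized measure.

We use Campanato's criterion: if $\inf_c\|\phi-c\|_r\le Cr^\gamma$ for all such $X$ and all small $r$, then $\phi\in C^{\gamma/3}(\cB')$. Indeed, the means over $Q_r(X)$ converge at the rate $r^\gamma$, and $Q_r(X)$ and $Q_r(X')$ share half of their measure when $|X-X'|\le c'r^3$.
\smallskip

\emph{Step 1. Freezing the coefficient.} Suppose $\pa_tk+|z|\pa_xk=\pa_z(a\pa_zk+G)$ in $Q_r(X)$, $r\le1$. We claim that there is an affine function $\ell(z)$ such that, for all $\vartheta\le\frac14$,
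\begin{equation}\label{eq:freeze}
\begin{gathered}
r|\ell'|\le C\big(\|k\|_r+r\|G\|_r\big),\\
\|k-\ell\|_{\vartheta r}\le C\big(\vartheta^2+\vartheta^{-3}r^\alpha\big)\|k\|_r+C\vartheta^{-3}r\|G\|_r.
\end{gathered}
\end{equation}
The energy estimate gives
\begin{equation}\label{eq:cacc}
\|\pa_zk\|_{r/2}\le C\big(r^{-1}\|k\|_r+\|G\|_r\big).
\end{equation}
Map $Q_r(X)$ onto $Q_1$ by a Galilean change of variables and a dilation. The transport coefficient becomes a function $b$ as in Lemma \ref{lem:model}, and $G$ becomes $rG$. In the new variables, let $h$ solve
\[
\pa_th+b\pa_xh-a_0\pa_z^2h=\pa_z\big(\mathbf 1_{Q_{1/2}}((a-a_0)\pa_zk+rG)\big)
\]
in $(-1,0)\times\R\times(-1,1)$, with zero initial and boundary values. By the energy estimate and \eqref{eq:cacc}, $\|h\|_{L^2}\le C(r^\alpha\|k\|_r+r\|G\|_r)$. Lemma \ref{lem:model} applies to $k-h$. Let $\ell$ be its first order Taylor polynomial in $z$ at the origin. Then \eqref{eq:freeze} follows, since $|Q_\vartheta|=\vartheta^6|Q_1|$.

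Below, $r_j=\vartheta^jr_0$, where first $\vartheta$ and then $r_0$ are chosen small.
\smallskip

\emph{Step 2. Proof of \eqref{eq:lin0}.} Apply \eqref{eq:freeze} to $k=g-c$ and $G=F$. The numbers $E_j=\inf_c\|g-c\|_{r_j}$ satisfy
\[
E_{j+1}\le C(\vartheta+\vartheta^{-3}r_0^\alpha)E_j+C\vartheta^{-3}r_j\le\tfrac12E_j+C'r_j.
\]
Hence $E_j\le Cr_j^\gamma$ for some $\gamma>0$.
\smallskip

\emph{Step 3. Proof of \eqref{eq:lin1}.} Let $F_0$ be the value at $X$ of the unextended function $F$. For an affine function $\ell_j(z)$ of slope $s_j$, put $k_j=g+F_0|z|/a_0-\ell_j$. Then
\[
a\pa_zg+F=a\pa_zk_j+G_j+a_0s_j,\qquad G_j=(a-a_0)s_j+F-\frac a{a_0}F_0\sgn z.
\]
So $k_j$ solves the equation of Step 1 with $G=G_j$, and $\|G_j\|_{r_j}\le Cr_j^\alpha(1+|s_j|)$. Start from $\ell_0=0$, and let $\ell_{j+1}-\ell_j$ be the function given by \eqref{eq:freeze} for $k_j$ and $r_j$. With $e_j=\|k_j\|_{r_j}/r_j$, we get
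\[
e_{j+1}\le\tfrac12e_j+Cr_j^\alpha(1+|s_j|),\qquad|s_{j+1}-s_j|\le C_1e_j+Cr_j^\alpha(1+|s_j|).
\]
The numbers $N_j=1+|s_j|+2C_1e_j$ satisfy $N_{j+1}\le(1+Cr_j^\alpha)N_j$, so they are bounded. Hence $e_j\le Cr_j^\gamma$ for some $\gamma\in(0,\alpha)$. By \eqref{eq:cacc},
\[
\|a\pa_zg+F-a_0s_j\|_{r_j/2}\le Cr_j^\gamma.
\]
Thus $a\pa_zg+F$ is H\"older continuous on $\cB'$, and so is $\pa_zg$.
\end{proof}

\subsection{Higher order estimates}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
We shrink the box finitely many times without further mention. Let $\pa^m$ denote any derivative of order $m$ in $(t,x)$. We show by induction on $m$ that $g=\pa^m\rho$ and $\pa_zg$ are H\"older continuous, with controlled exponents and norms, and that in the weak sense
\[
\pa_tg+z\pa_xg=\pa_z\Gamma_m,\qquad\Gamma_m|_{z=0}=0,\qquad\Gamma_m=\pa^m\big(\rho^{-2}\pa_z\rho+P\rho\big).
\]
For $m=0$, this follows from Lemma \ref{lem:holder}, \eqref{eq:rho} and \eqref{eq:lin1}. For $m\ge1$,
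\begin{equation}\label{eq:Gamma}
\Gamma_m=\rho^{-2}\pa_zg+\big(P-2\rho^{-3}\pa_z\rho\big)g+R_m,
\end{equation}
where $R_m$ is a smooth function of $(t,x)$ and of $\pa^j\rho,\pa^j\pa_z\rho$ with $j<m$.

Assume the claim up to order $m$. Let $g^h$ be the translate of $g$ by $h>0$ in $x$, or backward in $t$, and let $\delta_hg=g^h-g$. Then
\[
\delta_h\Gamma_m=(\rho^h)^{-2}\pa_z\delta_hg+F_h,\qquad|F_h|\le C\big(|\delta_hg|+h\big).
\]
For $m=0$, this holds because $\pa_z\rho$ is bounded. For $m\ge1$, it holds because $\rho$, $\pa_z\rho$ and $R_m$ are Lipschitz in $(t,x)$, while $g$ and $\pa_zg$ are bounded. By \eqref{eq:lin0},
\begin{equation}\label{eq:diff}
\|\delta_hg\|_{C^\beta}\le C\big(\|\delta_hg\|_{L^\infty}+h\big),
\end{equation}
and we may assume that $1/\beta$ is not an integer.

If $|\delta_hg|\le Ch^s$ with $s=j\beta<1$, then \eqref{eq:diff} gives $|\delta_h^2g|\le Ch^{s+\beta}$. Summing the identity $2\delta_h=\delta_{2h}-\delta_h^2$ over dyadic scales, we get $|\delta_hg|\le Ch^{\min\{s+\beta,1\}}$. Starting from $s=0$, we reach $|\delta_hg|\le Ch$ in finitely many steps. Now $\delta_hg/h$ is bounded in $C^\beta$ by \eqref{eq:diff}, and its $z$-derivative is bounded in $L^2$ by the energy estimate. Letting $h\to0$, we find that $\pa^{m+1}\rho$ is H\"older continuous and solves the equation of order $m+1$. By \eqref{eq:Gamma} and \eqref{eq:lin1}, $\pa_z\pa^{m+1}\rho$ is H\"older continuous as well. This completes the induction.

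The remaining derivatives are obtained by differentiating
\[
\pa_z^2\rho=\rho^2\big(\pa_t\rho+z\pa_x\rho-P\pa_z\rho\big)+2\rho^{-1}(\pa_z\rho)^2.\qedhere
\]
\end{proof}

\section{Back flow under a steady outer flow}

\begin{proposition}\label{prop:back}
Let $U$ be as in Theorem \ref{thm:3}. In the periodic case, consider only solutions with the period of $U$. Then no solution of \eqref{eq:C} is admissible on $[0,T]$ for every $T$.
\end{proposition}

\begin{proof}
Suppose there is such a solution. We work with \eqref{eq:K} and $\rho=1/f$ in $\Omega=\{0\le z<U(x)\}$, where $x$ ranges over the circle or over the bounded interval $I$. Here $P=-UU'$ is positive somewhere, and $P'$ is bounded by \eqref{ass:U2}. Choose $L>0$ with $L^2\ge2\|P'\|_{L^\infty}$, and introduce
\[
H=\tfrac12(U^2-z^2),\qquad s=P-Lz.
\]
On $\{s\ge0\}$ we have $z\le P/L$. Hence
\begin{equation}\label{eq:Hs}
DH=0\quad\text{in }\Omega,\qquad Ds=zP'+LP\ge\tfrac L2s\quad\text{on }\{s\ge0\}.
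\end{equation}
Since $K$ does not depend on time and $\sigma(1-\eta)\le C\sqrt{1-\eta}$, Lemma \ref{lem:upper} gives
\begin{equation}\label{eq:fH}
f\le C\sqrt H\le C\qquad\text{for all }t\ge0.
\end{equation}
For $\varphi\in C_c^2(\Omega)$, an integration by parts in \eqref{eq:weak} gives
\begin{equation}\label{eq:mom}
\frac d{dt}\int_\Omega\rho\varphi=\int_\Omega\rho D\varphi-\int_\Omega f\pa_z^2\varphi-\int_{z=0}f\pa_z\varphi.
\end{equation}
Let $\phi_\eps$ be smooth, with $\phi_\eps=0$ on $[0,\eps]$, $\phi_\eps'=1$ on $[2\eps,\infty)$ and $\phi_\eps''\ge0$. Then $\phi_\eps(H)$ has compact support in $\Omega$, and the mass $\mathcal M_\eps(t)=\int_\Omega\rho\,\phi_\eps(H)$ satisfies
\[
\mathcal M_\eps'=\int_\Omega f\big(\phi_\eps'(H)-z^2\phi_\eps''(H)\big).
\]
By \eqref{eq:fH} and $\int z\phi_\eps''(H)\,dz\le1$, we obtain, with $C$ independent of $\eps$,
\begin{equation}\label{eq:mass}
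\int_{\{H\ge2\eps\}}f-C\sqrt\eps\le\mathcal M_\eps'\le C.
\end{equation}

\emph{Step 1. The mass near the adverse part of the wall is bounded.} Let $m_\eps(t)=\int_\Omega\rho\,s_+^3\phi_\eps(H)$. By \eqref{eq:Hs}--\eqref{eq:mom}, $m_\eps'\ge\frac{3L}2(m_\eps-C_\eps)$. If $m_\eps$ ever exceeded $C_\eps$, it would grow exponentially. But $m_\eps\le C\mathcal M_\eps$ grows at most linearly, by \eqref{eq:mass}. Therefore
\begin{equation}\label{eq:trap}
m_\eps(t)\le C_\eps\qquad\text{for all }t\ge0.
\end{equation}

\emph{Step 2. The mass grows linearly.} Fix a compact set $E\subset\Omega\cap\{s>0\}$ of positive measure, and $\eps_0>0$ with $H\ge2\eps_0$ on $E$. By \eqref{eq:trap} for $\eps_0$, $\int_E\rho$ is bounded in time. By the Cauchy--Schwarz inequality, $\int_Ef\ge|E|^2/\int_E\rho\ge2c_0>0$. Now fix $\eps\le\eps_0$ so small that $C\sqrt\eps\le c_0$ in \eqref{eq:mass}. Then
\begin{equation}\label{eq:linear}
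\mathcal M_\eps(t)\ge c_0t.
\end{equation}

\emph{Step 3. The mass grows sublinearly.} Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$. For $0<\delta<1$, put $\varphi=\phi_\eps(H)\chi(s/\delta)$. Then $D\varphi\le0$ by \eqref{eq:Hs}. For each $x$, the derivatives of $\chi(s/\delta)$ are supported in a $z$-interval of length at most $\delta/L$. So, with $C$ independent of $\delta$,
\[
\int|\pa_z^2\varphi|\,dz+|\pa_z\varphi(x,0)|\le C/\delta.
\]
Let $\nu(\delta)$ be the measure of $\{x:0<P(x)<\delta\}$. It is positive, and it tends to zero as $\delta\to0$.

Apply Lemma \ref{lem:kato} with the constant $k=\delta\sqrt{\nu(\delta)}$ as subsolution and $f$ as supersolution. Here $0\le G\le k$ and $J[k]=-P/k$, while $\varphi(x,0)=0$ where $P\ge\delta$. After an integration by parts in the term with $\pa_zG$, we get
\[
\Big[\int_\Omega\big(\rho-k^{-1}\big)_+\varphi\Big]_0^t\le Ct\Big(\frac k\delta+\frac{\delta\nu(\delta)}k\Big)=2Ct\sqrt{\nu(\delta)}.
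\]
Also $\phi_\eps(H)-\varphi\le8\delta^{-3}s_+^3\phi_\eps(H)$. Together with \eqref{eq:trap}, this gives
\[
\mathcal M_\eps(t)\le C_\delta+2Ct\sqrt{\nu(\delta)}.
\]
For small $\delta$ and large $t$, this contradicts \eqref{eq:linear}.
\end{proof}

\section{Proof of Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3}}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By \eqref{ass:data}, the Crocco transform $w_0$ of the datum satisfies \eqref{eq:adm}. By Proposition \ref{prop:exist} and Lemma \ref{lem:comp}, there are a maximal $T^*>0$ and a unique $w$ with initial value $w_0$ that is admissible on $[0,T]$ for all $T<T^*$.
\smallskip

\emph{Regularity.} Let $(t_0,x_0)\in[t_1,T]\times I$ and $U_0=U(t_0,x_0)$. Put $x=x_0+U_0\tilde x$ and $\widetilde U(t,\tilde x)=U(t,x)/U_0$. Then
\[
\widetilde U(t_0,0)=1,\qquad\pa_{\tilde x}\widetilde U=\pa_xU,\qquad\pa_t\widetilde U=\kappa\widetilde U,\qquad\widetilde U\pa_{\tilde x}=U\pa_x.
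\]
So in the variable $\tilde x$, the function $w$ solves \eqref{eq:C} with outer flow $\widetilde U$. On a small neighborhood of $(t_0,0)$, of size independent of $(t_0,x_0)$, the function $\widetilde U$ is as close to $1$ as we wish, and its derivatives are uniformly bounded by \eqref{ass:U2}. Apply Proposition \ref{prop:reg} to $f=\widetilde Uw$. It shows that $w$ is smooth for $t>0$, and that all $\pa_t^i(U\pa_x)^j\pa_\eta^kw$ are bounded on $[t_1,T]\times I\times[0,\eta_1]$ for each $\eta_1<1$.

Since $\int_0^1ds/\sigma(s)=\infty$, we have $Y\to\infty$ as $\eta\to1$, uniformly on $[0,T]\times I$. Let $\theta(t,x,\cdot)$ be the inverse of $Y(t,x,\cdot)$, and set $u=U\theta$ and $v=-\int_0^y\pa_xu\,dy'$. By Section 2.1, this is a smooth solution of \eqref{eq:P}, and it has the stated bounds. As $t\to0$, we have $\rho(t)\to1/w_0$ in $L^2_{loc}$. Hence $Y(t)\to Y(0)$ and $u(t)\to u_0$ in $L^1_{loc}$.
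\smallskip

\emph{Uniqueness.} The transform of any monotonic solution solves \eqref{eq:C} for $t>0$ and satisfies \eqref{eq:adm}. The energy estimate shows that $\pa_\eta w\in L^2_{loc}$ up to $t=0$. The identity $\int\rho\varphi\,dxd\eta=\int\varphi(x,\theta)\,dxdy$ shows that $\rho(t)\rightharpoonup1/w_0$. So the transform is admissible, and it coincides with $w$.
\smallskip

\emph{The criterion.} Let $T^*<\infty$, and let $K$ be the bound on $[0,T^*+1]$. The function $\tau$ is positive and bounded on $(0,T^*)$. Lemma \ref{lem:lower} with $\delta=\frac14e^{-KT^*}$ therefore gives $c_1>0$, independent of $t$, such that
\[
w(t,x,\eta)\ge c_1\tau(t)\quad\text{for }\eta\le\tfrac12,\qquad c_1\tau(t)\le1.
\]
Proposition \ref{prop:exist}, applied at time $t$, continues the solution up to $t+c\,c_1^2\tau(t)^2$. This time is at most $T^*$, which is \eqref{eq:crit}.
\smallskip

\emph{Favorable pressure gradient.} If $\pa_xp\le0$, then $A|_{\eta=0}=-\pa_xp/U\ge0$. Suppose $T^*<\infty$, and choose $t_2\in(0,T^*)$ with $K(T^*-t_2)\le\frac14$. For $t\ge t_2$ and $0<m\le1$, let
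\[
\underline w=me^{-(K+1)(t-t_2)}\Big(\big(\tfrac14+K(T^*-t)\big)^2-\eta^2\Big).
\]
Where $\underline w>0$, we have $\cL\underline w\le-\underline w+2m\underline w^2\le0$. Also $J[\underline w]\ge0$, and $\underline w\le w$ at $t_2$ if $m$ is small. By Lemma \ref{lem:comp}(b), $\tau$ has a positive lower bound on $(0,T^*)$. This contradicts \eqref{eq:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The function $f$ is locally bounded up to $t=T$. By Lemma \ref{lem:local}(a), it has a positive lower bound near $(T,x_0,z_0)$ whenever $0\le z_0<U(T,x_0)$ and either $z_0>0$ or $x_0\notin\Sigma$. Apply Proposition \ref{prop:reg} on boxes whose final time increases to $T$. The constants are uniform, so $f$ extends smoothly and positively to all these points. Now $u(t,x,\cdot)$ is the inverse of
\begin{equation}\label{eq:inverse}
z\mapsto\int_0^z\frac{dz'}{f(t,x,z')},
\end{equation}
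and this function tends to infinity as $z\to U$, also at $t=T$, by the upper bound for $\pa_y\theta$. This proves (i).

If $P\le0$ near $(T,x_0)$, then Lemma \ref{lem:local}(a) with $z_0=0$ shows that $x_0\notin\Sigma$. This proves (ii).

If $P(T,x_0)>0$, then $f\ge c\sqrt z$ near $(T,x_0,0)$ by Lemma \ref{lem:local}(b). By dominated convergence, the function \eqref{eq:inverse} is continuous in $(t,x,z)$ up to $t=T$, for $x$ near $x_0$. It is strictly increasing in $z$, so its inverse is continuous too. Finally, $\pa_yu\ge c\sqrt u$ gives $\sqrt u\ge cy/2$, and hence $\pa_yu\ge c^2y/2$ for small $y$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $W$ be the maximal admissible solution with initial value $(2K+1)^{1/2}\sigma(1-\eta)$, and let $T_W$ be its existence time. In the periodic case, $W$ is periodic by uniqueness. Proposition \ref{prop:back} gives $T_W<\infty$.

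Suppose that some solution $w$ has $T^*>1+T_W$. By Lemma \ref{lem:upper}, $w(1)\le W(0)$. By Lemma \ref{lem:comp}(b), $w(1+t)\le W(t)$ for $t<T_W$. So $W$ has a positive lower bound on the wall for $t<T_W$, which contradicts \eqref{eq:crit} for $W$. Hence $T^*\le T_U:=1+T_W$.
\end{proof}

\end{document}
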